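\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\K{\mathbb K}\def\HH{\mathbb H}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fl{\mathfrak l}\def\fn{\mathfrak n}\def\fq{\mathfrak q}\def\fs{\mathfrak s}
\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\cY{\mathcal Y}\def\bt{\mathbf t}\def\la{\langle}\def\ra{\rangle}
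\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\av}{av}

\title{Epsilon dichotomy for spherical varieties:\\ the Archimedean discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine homogeneous spherical variety of a reductive group over $\R$.
We determine the discrete part of $L^2(X(\R))$.
Every eigenspace of the invariant differential operators, including those with singular infinitesimal character, is an explicit direct sum of modules $A_\fq(\lambda)$.
The summands are selected by a lattice condition and by a sign condition, which is read off from the facets of the weight cone of $X$.
This extends the classification of Flensted-Jensen and Oshima--Matsuki beyond symmetric spaces.
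For twisted linear models the sign condition is the epsilon dichotomy.
Along the way we prove a product formula of Gindikin--Karpelevich type for $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $G_\C$ be a connected reductive group and $H_\C$ a reductive subgroup, both defined over $\R$.
Assume that $X=G_\C/H_\C$ is spherical, that is, a Borel subgroup has an open orbit in it.
Let $G$ be the identity component of the group of real points of $G_\C$, $K$ a maximal compact subgroup and $\fg=\fk\oplus\fs$ the Cartan decomposition.
The manifold $X(\R)$ is a finite union of $G$-orbits and has an invariant measure.

The coordinate ring is a multiplicity free sum $\C[X]=\bigoplus_{\mu\in\Lambda^+}V_\mu$, where $V_\mu$ has a highest weight vector $f_\mu$ of weight $\mu$.
Here $\Lambda^+=\Lambda\cap C$ for a lattice $\Lambda$ and a rational polyhedral cone $C$ spanning $\fa^*:=\Lambda\otimes\R$.
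Let $L$ be the Levi subgroup of $G_\C$ centralizing $\fa^*$.
Write $\rho_L$ for the half sum of its positive roots and $\rho$ for the half sum of the other positive roots.
Knop \cite{Kno94b} identified the algebra $Z$ of invariant differential operators on $X$ with $\C[\fa^*_\C]^{W_X}$, where $W_X$ is the little Weyl group, in such a way that $z\in Z$ acts on $V_\mu$ by $z(\mu+\rho)$.
For $\lambda\in\fa^*_\C$ put
\[
\cE_\lambda=\{f\in L^2(X(\R))\mid \text{$f$ is $K$-finite and $zf=z(\lambda)f$ for all $z\in Z$}\}.
\]
The discrete part of $L^2(X(\R))$ is the closure of $\bigoplus_{\lambda\in\fa^*_\C/W_X}\cE_\lambda$.
We describe $\cE_\lambda$ by comparing two sign characters of $\Lambda$.

The first one does not involve the real form.
Call a primitive element $\nu$ of the dual lattice $\Lambda^\vee$ \emph{reflective} if its kernel is the mirror of a reflection in $W_X$.
Call it a \emph{facet normal} if it is nonnegative on $C$ and vanishes on a facet of $C$.
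Set
\[
\Theta=\{\pm w\nu\mid w\in W_X,\ \text{$\nu$ is a facet normal which is not reflective}\}.
\]
We will see that $\Theta=\Theta^+\sqcup-\Theta^+$, where $\Theta^+$ consists of the elements that are nonnegative on $C$.
Take the open Weyl chamber of $W_X$ that meets $C$ and remove the kernels of all $\nu\in\Theta$.
A connected component $\cC$ of what remains is called a \emph{chamber}, and we put
\[
\varepsilon_\cC(\mu)=\prod_{\nu\in\Theta^+}\sgn(\nu|_\cC)^{\la\mu,\nu\ra}\qquad(\mu\in\Lambda).
\]

The second character does not involve the chamber.
An \emph{elliptic frame} is a map $\iota=\Ad^*(g)|_{\fa^*}$, $g\in G_\C$, with image in $\sqrt{-1}\fk^*$.
Let $\cY$ be the finite, possibly empty, set of elliptic frames up to $K$-conjugacy.
Put $f^\iota_\mu=gf_\mu$ and
\[
\omega_\iota(\mu)=\sgn\av\bigl(f^\iota_\mu\,\overline{f^\iota_\mu}\bigr)\qquad(\mu\in\Lambda^+),
\]
where $\av\colon\C[X]\to\C$ is the invariant projection and the bar is complex conjugation of functions on $X(\R)$.
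Thus $\omega_\iota(\mu)$ is the sign of the $G$-invariant Hermitian form of $V_\mu$ on an extremal line.
It extends to a character of $\Lambda$ (Lemma \ref{lem:real}).

A frame $\iota$ and a chamber $\cC$ determine a parabolic subalgebra $\fq=\fl_\iota\oplus\fu$ of $\fg_\C$, stable under the Cartan involution: the roots of $\fu$ are those that are positive on $\iota\cC$.
We write
\[
\delta_\iota=\rho(\fu\cap\fs_\C)-\rho(\fu\cap\fk_\C),\qquad
\pi(\iota,\lambda)=A_\fq(\iota\lambda-\rho(\fu)).
\]
Our main result is the following classification.

\begin{theorem}\label{thm:main}
If $\cE_\lambda\neq0$, then $\lambda$ belongs to $\fa^*$ and is $W_X$-regular.
Let $\lambda\in\fa^*$ be $W_X$-regular and lie in the closure of a chamber $\cC$. Then
\[
\cE_\lambda\cong\bigoplus_\iota\pi(\iota,\lambda),
\]
where $\iota$ runs over the elements of $\cY$ such that
\begin{enumerate}
\item[(a)] $\iota\lambda+\delta_\iota\in\iota\Lambda$;
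\item[(b)] $\omega_\iota=\varepsilon_\cC$.
\end{enumerate}
\end{theorem}

When the numbers $2\la\lambda,\nu\ra$ ($\nu\in\Theta$) are odd integers, $\varepsilon_\cC$ is a character of symplectic root numbers and (b) is an epsilon dichotomy; see Section \ref{sec:root}.

If $X$ is symmetric, then $\Theta$ is empty.
In that case the discrete series were constructed by Flensted-Jensen \cite{FJ80} and classified by Oshima and Matsuki \cite{OM84}; see \cite{Vog88} for their description as $A_\fq(\lambda)$.
These works rest on a duality that requires an involution.
Some non-symmetric examples were treated by Kobayashi \cite{Kob94}, and root number criteria have been established model by model, for instance in \cite{He17,WZ22,ST23}.
For real spherical spaces, Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS21} decomposed $L^2$ in terms of twisted discrete series, which they left undetermined.
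Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS20} proved that the infinitesimal characters of discrete series are real and lie in a lattice.
They regarded an explicit parametrization as out of reach, and asked to what extent these representations are cohomologically induced.
Harris and Oshima \cite{HO24} showed that they are so when the infinitesimal character is far from the walls, and determined the asymptotic cone of the parameters that occur.
Theorem \ref{thm:main} gives the exact parameters and multiplicities.
Its shape agrees with the conjectures of \cite{SV17,BZSV24}; those of \cite{SV17} on the discrete spectrum were checked for classical symmetric spaces in \cite{MR19}.

We note what is not claimed.
The modules $\pi(\iota,\lambda)$ are in the weakly fair range.
Outside the good range they may be zero or reducible, and we do not decide when this happens.
We do not construct Arthur packets.
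Nor do we treat real spherical spaces whose complexification is not affine and spherical.

We deduce Theorem \ref{thm:main} from two statements.
The first one reduces every parameter to a large one.
Generic elements, test cones and the translation functor $\psi^\eta_\lambda$ are defined in Section \ref{sec:notation}.

\begin{theorem}\label{thm:translation}
If $\cE_\lambda\ne0$, then $\lambda$ is real and $W_X$-regular.
If $\lambda\in\fa^*$ is $W_X$-regular and $\Gamma$ is a test cone for $\lambda$, then $\cE_\lambda\cong\psi^\eta_\lambda(\cE_{\lambda+\eta})$ for all sufficiently long $\eta\in\Lambda\cap\Gamma$.
\end{theorem}

The second one concerns large parameters.

\begin{theorem}\label{thm:large}
Let $\cC$ be a chamber and let $\eta\in\Lambda\cap\cC$ be generic.
\begin{enumerate}
\item Let $\lambda\in\fa^*$. For every large integer $N$ there is a set $J\subset\cY$ of frames satisfying {\rm(a)} and {\rm(b)} such that $\cE_{\lambda+N\eta}\cong\bigoplus_{\iota\in J}\pi(\iota,\lambda+N\eta)$.
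\item If $\iota$ satisfies {\rm(b)}, there are $\lambda_N=N\eta+o(N)$ in $\fa^*$ such that, for large $N$, the space $\cE_{\lambda_N}$ contains a $K$-type with an extremal weight $N\iota\eta+o(N)$.
\end{enumerate}
\end{theorem}

As an illustration, consider the twisted linear models studied by Suzuki and Tamori \cite{ST23}.
Let $G_n=\GL_{2n}(\R)$ and $\epsilon=-1$, or $G_n=\GL_n(\HH)$ and $\epsilon=1$.
For $k\in\Z$ put $\chi_k(z)=(z/|z|)^k$ and $\phi_k=\Ind_{\C^\times}^{W_\R}\chi_k$.

\begin{corollary}\label{cor:linear}
The discrete part of $L^2(G_n/\GL_n(\C),\chi_l\circ\det)$ is the multiplicity free sum of the representations with $L$-parameter $\phi_{k_1}\oplus\dots\oplus\phi_{k_n}$, where $k_1>\dots>k_n>0$, each $k_i-l$ is odd, and $\varepsilon(\phi_{k_i}\otimes\phi_{-l})=\epsilon\,\chi_l(-1)$ for each $i$.
\end{corollary}

The product of these $n$ identities is the root number formula of \cite[Theorem 1.1]{ST23}.

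\subsection{Outline of the proof}
Multiplication by $V_\mu\subset\C[X]$ moves the eigenvalue $\lambda$ by the weights of $V_\mu$.
Moving by $\mu$ and back is multiplication by a rational function $c_\mu(\lambda)$.
We show that $c_\mu$ is a product of linear factors and their inverses, indexed by $\Theta$ and by the reflections of $W_X$ (Theorem \ref{thm:product}).
The proof is a count of degrees and does not use the classification of spherical varieties.
For symmetric spaces the formula reflects that of Gindikin and Karpelevich, and a $p$-adic analogue is due to Sakellaridis \cite{Sak13}.
The decomposition of differential operators into shifts follows Knop \cite{Kno00}, and translation of eigenfunctions on symmetric spaces appears in \cite{OM84,Vog88}.

The product formula is used twice.
The position of its zeros shows that an eigenfunction survives when its eigenvalue is pushed away from the origin.
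Regular singularities at infinity, in the manner of \cite{KO77}, show that it stays square integrable.
This leads to Theorem \ref{thm:translation}.
On the other hand, the sign of $c_\mu$ at infinity in $\cC$ is $\varepsilon_\cC(\mu)$.
It follows that (b) holds exactly when a certain torus in a fibre of the moment map has a real point.
For large $\lambda$, a lowest $K$-type vector in $\cE_\lambda$ concentrates on the real points of this torus, like the localized vectors of \cite{NV21}.
After rescaling it converges to a Gaussian, which forces both (a) and multiplicity one.

Section \ref{sec:2} explains the root numbers and derives Theorem \ref{thm:main} from the other two theorems.
Section \ref{sec:3} collects facts on spherical varieties.
Section \ref{sec:4} contains the algebraic part of the proof and Section \ref{sec:5} the analytic part.

\subsection{Notations}\label{sec:notation}
Fix a nondegenerate invariant form on $\fg$ that is positive on $\fs$ and negative on $\fk$.
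It gives an inner product on weights and lets us view weights as elements of $\fg_\C^*\cong\fg_\C$.
Its Casimir element $\Omega$ maps to $\Omega(\lambda)=(\lambda,\lambda)-(\rho,\rho)$ in $Z$.
Let $T\subset K$ be a maximal torus; frames are taken with image in $\sqrt{-1}\ft^*$.
We normalize $A_\fq(\chi)$ as in \cite{KV95}.
So $\pi(\iota,\lambda)$ has infinitesimal character $\lambda+\rho_L$ and, in the good range, is irreducible with lowest $K$-type $\iota\lambda+\delta_\iota$.

For $\eta\in\Lambda$ let $F_\eta$ be the irreducible $G_\C$-module with extremal weight $\eta$.
For a $\fg$-module $\cM$, let $\psi^\eta_\lambda(\cM)$ be the generalized eigenspace of $\Omega$ in $F_\eta^*\otimes\cM$ for the eigenvalue $\Omega(\lambda)$.

Let $\cL\subset\Lambda^\vee$ be the finite set formed by $\Theta$, the reflective elements, and the $W_X$-translates of the boundary valuations of Section \ref{sec:boundary}.
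\emph{Generic} means outside the zero set of a nonzero homogeneous polynomial on $\fa^*$.
This polynomial is divisible by all elements of $\cL$, and finitely many further factors, independent of $\lambda$, are added during the proofs.
A \emph{test cone} for $\lambda\in\fa_\C^*$ is a closed convex cone $\Gamma\subset\fa^*$ with nonempty interior whose nonzero elements $\eta$ are generic and satisfy $\la\re\lambda,\nu\ra\la\eta,\nu\ra\geq0$ for all $\nu\in\cL$.
Test cones exist, and for $\lambda\in\overline\cC$ we may take $\Gamma\subset\cC\cup\{0\}$.

We write $\cD$ for the ring of algebraic differential operators on $X$, $R=\C[\fa_\C^*]$, and $\K$ for the fraction field of $R$.
``Almost all $\kappa$'' means all $\kappa\in\Lambda^+$ outside some hypersurface.

\section{Reduction}\label{sec:2}

\subsection{Root numbers}\label{sec:root}
For odd $k$ the representation $\phi_k$ is symplectic, with root number $\varepsilon(\phi_k)=\sqrt{-1}^{\,|k|+1}=\sgn(k)(-1)^{(k+1)/2}$.
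Let $\lambda\in\cC$ and suppose that every $k_\nu=2\la\lambda,\nu\ra$, $\nu\in\Theta$, is an odd integer.
Regard $\Theta$ as the set of weights of a symplectic representation of the dual torus $\Lambda\otimes\C^\times$.
The parameter $\lambda$ turns it into the representation $S_\lambda=\bigoplus_{\nu\in\Theta^+}\phi_{k_\nu}$ of $W_\R$.
For $\mu\in\Lambda$, the element $s=\mu(-1)$ acts on the summand $\phi_{k_\nu}$ by $(-1)^{\la\mu,\nu\ra}$. Hence
\begin{equation}\label{eq:root}
\varepsilon_\cC(\mu)=\varepsilon\bigl(S_\lambda^{s=-1}\bigr)\prod_{\nu\in\Theta^+,\ \nu(s)=-1}(-1)^{(k_\nu+1)/2}.
\end{equation}
The last product depends only on $\lambda$ modulo $2\Lambda$ and plays the role of the determinant factors in \cite{GGP12}.

The parity hypothesis follows from (a) when $\Lambda$ is the whole character lattice and $W_X$ is the whole Weyl group, as for the Gan--Gross--Prasad pairs of corank one.
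Indeed, (a) then says that $\lambda\in\rho+\Lambda$, and $\la\rho,\nu\ra=\frac12$ for every facet normal $\nu\in\Theta$ by Theorem \ref{thm:product}.

\subsection{Reduction to Theorems \ref{thm:translation} and \ref{thm:large}}
Let $\lambda\in\fa^*$ and $\eta\in\Lambda$ lie in a common closed Weyl chamber of $G_\C$.
If $\beta\neq-\eta$ is an $L$-dominant weight of $F_\eta^*$, then
\begin{equation}\label{eq:fair}
|\lambda+\eta+\beta+\rho_L|^2-|\lambda+\rho_L|^2=2(\lambda,\eta+\beta)+2(\rho_L,\beta)+|\eta+\beta|^2>0 .
\end{equation}
Tensoring with $F_\eta^*$ commutes with cohomological induction.
Filter $F_\eta^*|_\fq$ by irreducible $\fl_\iota$-modules.
By \eqref{eq:fair} only the line of weight $-\iota\eta$ contributes to $\psi^\eta_\lambda$.
This gives the standard formula
\begin{equation}\label{eq:Aq}
\psi^\eta_\lambda(\pi(\iota,\lambda+\eta))\cong\pi(\iota,\lambda)\qquad(\lambda,\eta\in\overline\cC).
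\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:translation} and \ref{thm:large}]
Take a test cone $\Gamma\subset\cC\cup\{0\}$ for $\lambda$ and a point $\eta\in\Lambda$ in its interior.
Let $J_N$ be the set given by Theorem \ref{thm:large} (1).
By Theorem \ref{thm:translation} and \eqref{eq:Aq}, for large $N$ we have
\begin{equation}\label{eq:upper}
\cE_\lambda\cong\bigoplus_{\iota\in J_N}\pi(\iota,\lambda).
\end{equation}
It remains to show that a frame $\iota$ satisfying (a) and (b) lies in $J_N$ for large $N$.
Represent all frames $\iota'$ so that $\iota'\eta$ is dominant for $K$.

Take $\lambda'=\lambda_M$ as in Theorem \ref{thm:large} (2), with $M$ large.
Then $\lambda'\in\Gamma$ and $\Gamma$ is a test cone for $\lambda'$.
By \eqref{eq:upper} for $\lambda'$, the $K$-type provided by that theorem lies in some $\pi(\iota',\lambda')\subset\cE_{\lambda'}$, where $(\iota',\lambda')$ satisfies (a).
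So its highest weight is $\iota'\lambda'+\delta_{\iota'}+\beta$ with $\beta$ a sum of weights of the nilradical, and $(\iota'\lambda',\beta)\geq0$.
This weight has length $|\lambda'|+o(M)$, whence $\beta=o(M)$.
Thus $\iota'\eta=\iota\eta$ for large $M$, and $\iota'=\iota$ because the centralizer of $\eta$ is $L$.

Fix such an $M$.
Both $\lambda$ and $\lambda'$ satisfy (a) for $\iota$, so $\lambda-\lambda'\in\Lambda$.
For large $N$ we may translate from $\lambda+N\eta$ to $\lambda'$, and we obtain $\cE_{\lambda'}\cong\bigoplus_{\iota'\in J_N}\pi(\iota',\lambda')$.
As $M$ is large, the modules $\pi(\iota',\lambda')$ are irreducible and have distinct lowest $K$-types.
Therefore $\iota\in J_N$.
\end{proof}

\section{Preliminaries on spherical varieties}\label{sec:3}

\subsection{Invariant operators and the moment map}
We use the following facts from \cite{Kno90,Kno94a,Kno94b}.
\begin{enumerate}
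\item[(K1)] $W_X$ is a reflection group preserving $\Lambda$. Its elements are restrictions of elements of the Weyl group of $G_\C$, and $C$ lies in one of its closed Weyl chambers.
\item[(K2)] The isomorphism $Z\cong R^{W_X}$ takes order to degree. The symbols of elements of $Z$ span $\C[T^*X]^{G_\C}$, and the quotient map $\Psi\colon T^*X\to\fa_\C^*/W_X$ is flat.
\item[(K3)] The open Borel orbit $X^\circ$ is stable under the standard parabolic subgroup $LU$. The group $U$ acts freely on it, and $X^\circ/U$ is a single $L$-orbit with coordinate ring $\bigoplus_{\kappa\in\Lambda}\C f_\kappa$.
\end{enumerate}
We normalize the $f_\kappa$ multiplicatively.
On $X^\circ$ the invariant density is $|f_{4\rho}|^{1/2}|du\,da|$, where $du$ and $da$ are invariant volume forms on $U$ and on the torus $X^\circ/U$.
In particular $\rho\in\fa^*$.
The map $\av$ is integration over a Zariski dense orbit of a compact form of $G_\C$.
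So $\C[X]$ has a positive definite invariant form, and $\cD$ is closed under its adjoint $D\mapsto D^\dagger$.

Let $D\mapsto{}^tD$ be the transpose for the invariant density, and write $V_\kappa^*\cong V_{\kappa^*}$.
The linear map $*$ preserves $C$ and $\rho$, and ${}^tz(\lambda)=z(\lambda^*)$.
Comparing symbols shows that $\lambda\mapsto-\lambda^*$ belongs to $W_X$.
It sends $C$ to $-C$, so it is the longest element $w_0$. Thus
\begin{equation}\label{eq:transpose}
\kappa^*=-w_0\kappa,\qquad {}^tz(\lambda)=z(-\lambda).
\end{equation}

Let $\Phi\colon T^*X\to\fg_\C^*$ be the moment map, so that $\Phi(\cdot)(Y)$ is the symbol of $Y\in\fg_\C$.
Write $\fh_x\subset\fg_\C$ for the isotropy algebra of $x\in X$.

\begin{lemma}\label{lem:fibre}
Let $\eta$ be generic.
The projection to $X$ identifies $\Phi^{-1}(\eta)\cap\Psi^{-1}(\eta)$ with an $L$-orbit $X_\eta\subset X^\circ$ isomorphic to $X^\circ/U$. Moreover:
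\begin{enumerate}
\item near $X_\eta$, the equation $\eta|_{\fh_x}=0$ defines $X_\eta$ as a reduced scheme;
\item for $x\in X_\eta$, the image of $\fh_x$ in $\fg_\C/\fl$ is Lagrangian for $\eta([\cdot,\cdot])$;
\item for $\mu\in\Lambda^+$, a nonzero vector of weight $-\mu$ in $V_{\mu^*}$ has no zero on $X_\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We follow \cite{Kno94a}.
For $x\in X^\circ$ consider the covector $d\log f_\eta(x)$, defined for all $\eta$ by linearity.
Its image under $\Psi$ is $\eta$, and its image under $\Phi$ agrees with $\eta$ on the Lie algebra of $LU$.
The group $U$ acts simply transitively on the linear forms with this restriction.
So the set $X_\eta$ where the moment equals $\eta$ is $L$-stable and maps isomorphically onto $X^\circ/U$.

Generic orbits of $H_\C$ in the orthogonal representation $\fh_\C^\perp$ are closed \cite{Lun72}.
Hence $\Psi^{-1}(\eta)$ is a single $G_\C$-orbit, of codimension $\dim\fa^*$, and the first assertion follows.
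The kernel of $d\Phi$ is the symplectic orthogonal of this orbit, so its dimension is $\dim X_\eta$.
This proves (1), since $\Phi^{-1}(\eta)$ is isomorphic to the zero scheme of $x\mapsto\eta|_{\fh_x}$.
The image in (2) is isotropic, and its dimension is $\dim U$ because $\dim X=\dim U+\dim\fa^*$.
Finally, if $n$ represents $w_0$, then $X_\eta=nX_{w_0\eta}$ and $nf_{\mu^*}$ has weight $-\mu$. This gives (3).
\end{proof}

\subsection{The boundary}\label{sec:boundary}
Fix a smooth toroidal completion $\overline X$ defined over $\R$, whose boundary has simple normal crossings over $\R$.
The algebra $\fg_\C$ generates the logarithmic tangent sheaf \cite{BB96}.
Hence $\fh_x$ extends to a vector bundle on $\overline X$.
Each boundary divisor has a nonzero \emph{valuation} $v\in\Lambda^\vee$: the function $f_\kappa$ has order $\la\kappa,v\ra$ along it.

Take algebraic local coordinates $(t_1,\dots,t_r,y)$ at a real point, with boundary $t_1\cdots t_r=0$ and valuations $v_i$.
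The form $du\,da$ generates the logarithmic canonical sheaf on an open set meeting every $G_\C$-orbit.
So the invariant measure is a smooth positive multiple of $\prod|t_i|^{2\la\rho,v_i\ra-1}dt\,dy$.
Put $\vartheta_i=t_i\partial_{t_i}+\la\rho,v_i\ra$.

Now fix $i$ and drop it from the notation.
On the complement of the other boundary divisors in the chart, let $\cV^0$ be the ring of algebraic differential operators that are logarithmic along $t=0$.
Put $\cV^k=t^k\cV^0$ for $k\in\Z$.
Then $\cV^0/\cV^1$ is a domain in which $\vartheta$ is central.
Set $l_w(\lambda)=\la w\lambda,v\ra$, and define $z_j\in Z$ by $\prod_{w\in W_X}(s-l_w)=\sum_js^jz_j$.

\begin{lemma}\label{lem:indicial}
We have $Z\subset\cV^0$, $Z\cap\cV^1=0$ and $\sum_j\vartheta^jz_j\in\cV^1$.
\end{lemma}
\begin{proof}
The order of vanishing along $t=0$ is $G_\C$-invariant, so it filters $\C[X]$ by sums of the $V_\kappa$.
The associated graded ring generates the function field of the normal bundle.
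Hence an operator lies in $\cV^k$ if and only if it raises the order of each element of $\C[X]$ by at least $k$.
On the image of $V_\kappa$ in the graded ring, $z$ acts by $z(\kappa+\rho)$ and $\vartheta$ acts by $\la\kappa+\rho,v\ra$.
\end{proof}

Let $H^\infty$ be the space of smooth vectors in $L^2(X(\R))$.
It is preserved by logarithmic operators, and so by $Z$.
Fix a positive $K$-invariant function $\bt$ on $X(\R)$ which is a smooth positive multiple of $|t_1\cdots t_r|$ in every chart.
Each $D\in\cD$ maps $H^\infty$ into $\bt^{-A}H^\infty$ for some $A$.

\subsection{The spectrum}
Multiplicities in $C^\infty(X(\R))$ are finite \cite{KO13}.
Hence $\cE_\lambda$ is a finite direct sum of irreducible unitary $(\fg_\C,K)$-modules, and $\cE_\lambda\subset H^\infty$.

Define $\sigma$ by $\overline{V_\kappa}=V_{\sigma\kappa}$. It is a linear involution preserving $C$ and $\rho$.
By \eqref{eq:transpose}, the formal adjoint of $z\in Z$ on $X(\R)$ is $\lambda\mapsto\overline{z(-\sigma\bar\lambda)}$.
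On a $K$-isotypic component of $L^2(X(\R))$, the bounded spectral subspaces of $\Omega$ consist of smooth vectors, and $Z$ acts on them by commuting bounded normal operators.
So $Z$ has a joint spectral measure there, and every point $\lambda$ of its spectrum satisfies
\begin{equation}\label{eq:hermitian}
-\sigma\bar\lambda\in W_X\lambda .
\end{equation}
If $\cY\neq\emptyset$, then $\overline{f^\iota_\mu}$ has weight $-\iota\mu$, and therefore $\sigma=-w_0$.

\begin{lemma}\label{lem:isolated}
Assume $\sigma=-w_0$.
\begin{enumerate}
\item A point of the spectrum whose real part is $W_X$-regular is real and isolated. In particular it is an eigenvalue.
\item Let $f$ be a $K$-finite eigenfunction of $Z$ with real $W_X$-regular eigenvalue $\lambda$. If $\bt^af\in H^\infty$ for all $a>0$, then $f\in\cE_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:hermitian} we have $\bar\lambda=w\lambda$ for some $w\in W_X$. As $w$ fixes $\re\lambda$, it is trivial.
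By the main theorem of \cite{DKKS21}, the Plancherel measure of $L^2(X(\R))$ is carried by the twisted discrete series of finitely many real spherical spaces.
By \cite[Theorem 1.1]{KKOS20}, the real parts of their infinitesimal characters lie in finitely many lattices.
So the real parts of the points of the spectrum form a closed discrete set.

(2) Put $u_a=\bt^af/\|\bt^af\|$.
All $\fg$-derivatives of $\log\bt$ are bounded, so conjugation by $\bt^a$ changes a logarithmic operator by $O(a)$.
The elliptic estimate for $2\Omega_K-\Omega$, where $\Omega_K$ is the Casimir element of $\fk$, then shows that $u_a$ is bounded in $H^\infty$ as $a\to0$.
Hence $(z-z(\lambda))u_a\to0$ for all $z\in Z$.
By (1), the distance from $u_a$ to a fixed finite-dimensional subspace of $\cE_\lambda$ tends to zero.
But if $f\notin L^2$, the unit vectors $u_a$ tend weakly to zero, which is a contradiction.
\end{proof}

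\section{Shift operators and the product formula}\label{sec:4}

\subsection{Shift operators}
For a finite-dimensional $G_\C$-module $F$ put $\cD(F)=\Hom_{G_\C}(F,\cD)$.
This is a $Z$-bimodule.
Its associated graded module is finitely generated and flat by (K2), so $\cD(F)$ is free of finite rank as a right $Z$-module.
Put $\cD(F)_R=\cD(F)\otimes_ZR$ and define $\cD(F)_\K$ likewise.
We let $r\in\K$ act on $V_\kappa$ by $r(\kappa+\rho)$.
Then each element of $\cD(F)_\K$ gives a map $F\otimes V_\kappa\to\C[X]$ for almost all $\kappa$.

\begin{lemma}\label{lem:faithful}
For almost all $\kappa$, the fibre of $\cD(F)$ at $\kappa+\rho$ maps isomorphically onto $\Hom_{G_\C}(F\otimes V_\kappa,\C[X])$.
\end{lemma}
\begin{proof}
Since $\C[X]$ is a simple $\cD$-module, surjectivity follows from the density theorem and complete reducibility.
For $a,b\in\cD(F)$ put $(a,b)=\sum_ib(x_i)^\dagger a(x_i)\in Z$, where $(x_i)$ is an orthonormal basis of $F$ for the compact form.
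The value of $(a,a)$ at $\kappa+\rho$ is a positive multiple of the squared norm of $a$ on $F\otimes V_\kappa$.
So $(a,a)\neq0$ for $a\neq0$, and the Gram determinant of a basis of $\cD(F)$ is nonzero.
Injectivity holds away from its zeros.
\end{proof}

Identities in $\cD(F)_\K$ can therefore be checked on almost all $V_\kappa$.
We say that $a$ has \emph{shift} $\eta$ if it maps $F\otimes V_\kappa$ into $V_{\kappa+\eta}$ for almost all $\kappa$.
In that case $ra=a\,r(\cdot+\eta)$ for $r\in\K$.
Every $a$ is the sum of its components
\begin{equation}\label{eq:component}
a^\eta=\prod_{\eta'\neq\eta}\frac{\Omega-\Omega(\cdot+\eta')}{\Omega(\cdot+\eta)-\Omega(\cdot+\eta')}\;a
\end{equation}
of shift $\eta$.
Here $\eta,\eta'$ run over the weights of $F$ in $\Lambda$, the operator $\Omega$ acts on the left, and the shifted functions act on the right.
The group $W_X$ acts on $\cD(F)_\K$ through $\K$, and $w(a^\eta)=a^{w\eta}$ for $a\in\cD(F)$.
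Since $V_{\kappa+\eta}$ occurs once in $F_\eta\otimes V_\kappa$, the elements of shift $\eta$ in $\cD(F_\eta)_\K$ form a line.
For $a\in\cD(F)_\K$ and $a'\in\cD(F^*)_\K$, put
\[
[a',a]=\sum_ia'(x^i)a(x_i)\in\K,
\]
where $(x_i)$ and $(x^i)$ are dual bases. If $a$ has shift $\eta$, only $a'^{\,-\eta}$ contributes.

Write each reflection of $W_X$ as $s_\gamma\lambda=\lambda-\la\lambda,\gamma^\vee\ra\gamma$, with $\gamma$ primitive in the intersection of $\Lambda$ and the root lattice of $G_\C$.
By (K1), $\gamma^\vee\in\Lambda^\vee$.
So $\gamma^\vee=k_\gamma\nu_\gamma$ with $\nu_\gamma$ reflective and $k_\gamma\in\{1,2\}$. Put
\[
\Delta_\eta(\lambda)=\prod_{\gamma}\ \prod_{0\leq j<\la\eta,\gamma^\vee\ra}(\la\lambda,\gamma^\vee\ra+j).
\]

\begin{lemma}\label{lem:poles}
Let $a\in\cD(F_\eta)$ and $a'\in\cD(F_\eta^*)$. Then $a^\eta\Delta_\eta\in\cD(F_\eta)_R$.
If $\nu$ is a facet normal with $\la\eta,\nu\ra<0$, then $[a',a^\eta]\Delta_\eta$ vanishes on $\rho+\ker\nu$.
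\end{lemma}
\begin{proof}
Fix an irreducible hypersurface $B\subset\fa_\C^*$.
For each weight $\eta'\neq\eta$ of $F_\eta$ in $\Lambda$, choose if possible $z_{\eta'}\in Z$ with $z_{\eta'}(\cdot+\eta)\not\equiv z_{\eta'}(\cdot+\eta')$ on $B$.
If there is none, some $w\in W_X$ satisfies $w(\lambda+\eta)=\lambda+\eta'$ on $B$.
Then $w=s_\gamma$, $\eta-\eta'=i\gamma$ with $i$ a positive integer, and $B=\{\la\lambda+\eta,\gamma^\vee\ra=i\}$.
From $|\eta'|\leq|\eta|$ we get $i\leq\la\eta,\gamma^\vee\ra$, so $\Delta_\eta$ vanishes on $B$.
This happens for at most one $\eta'$, and for it we take $z_{\eta'}=\Omega$.

Now $\prod_{\eta'}(z_{\eta'}-z_{\eta'}(\cdot+\eta'))a$ lies in $\cD(F_\eta)_R$ and equals $a^\eta r$, where $\ord_Br\leq\ord_B\Delta_\eta$.
This proves the first assertion.
The same element maps $F_\eta\otimes V_\kappa$ into $V_{\kappa+\eta}$ for every $\kappa\in\Lambda^+$, and to zero if $\kappa+\eta\notin\Lambda^+$.
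Taking $B=\rho+\ker\nu$ and $\kappa$ in the facet gives the second assertion.
\end{proof}

Let $I_\eta\subset\K$ be the $R$-module spanned by all $[a',a^\eta]$ with $a\in\cD(F_\eta)$ and $a'\in\cD(F_\eta^*)$.
It is a fractional ideal, and it is nonzero because $a'$ may be the adjoint of $a$.
Transposing the identity $[a',za]=\sum_{\eta'}[a',a^{\eta'}]\,z(\cdot+\eta')$ gives
\begin{equation}\label{eq:flip}
[a',a^\eta](\lambda)=[{}^ta,({}^ta')^{-\eta}](-\lambda).
\end{equation}
Together with the action of $W_X$, this shows
\begin{equation}\label{eq:symmetry}
I_{w\eta}=wI_\eta\qquad(w\in\pm W_X).
\end{equation}

\begin{lemma}\label{lem:move}
For $\eta'\in\Lambda$ there is $j\in\K^\times$ such that
\[
j(\cdot+\eta)I_\eta\subset I_{\eta+\eta'},\qquad j(\cdot+\eta)I_{\eta+\eta'}\subset I_\eta
\]
whenever $\eta\in\Lambda$ and $\eta'$ lie in a common closed Weyl chamber of $G_\C$.
\end{lemma}
\begin{proof}
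Choose a nonzero $b\in\cD(F_{\eta'})R$ of shift $\eta'$ and a nonzero $b'\in R\,\cD(F_{\eta'}^*)$ of shift $-\eta'$.
The latter exists because the operation $e\mapsto e\Omega-\Omega(\cdot-\eta'')e$ kills the component of shift $\eta''$ and no other.
Put $j=[b',b]$.
In $F_{\eta'}\otimes F_\eta$ the weight $\eta+\eta'$ arises in only one way, and only in the summand $F_{\eta+\eta'}$.
So composing with $b$ and $b'$ gives the first inclusion.

Conversely, let $e\in\cD(F_{\eta+\eta'})$ and $e'\in\cD(F_{\eta+\eta'}^*)$.
We can write $e^{\eta+\eta'}=ba$ and $e'^{\,-\eta-\eta'}=a'b'$ with $a\in\cD(F_\eta)_\K$ and $a'\in\cD(F_\eta^*)_\K$ of shifts $\eta$ and $-\eta$.
Then $[e',e^{\eta+\eta'}]=j(\cdot+\eta)[a',a]$.
Contracting $b'e$ over $F_{\eta'}$ gives an element of $R\,\cD(F_\eta)$ whose $\eta$-component is $ja$.
Contracting $e'b$ gives an element of $\cD(F_\eta^*)R$ whose $(-\eta)$-component is $a'j$.
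Hence $j(\cdot+\eta)^2[a',a]=[a'j,ja]$ lies in $I_\eta$.
\end{proof}

Choose finitely many generators $\eta'$ for the intersection of $\Lambda$ with each closed Weyl chamber of $G_\C$.
Let $\Sigma$ be the union of the zeros and poles of the corresponding functions $j$.
We require that the top degree part of an equation of $\Sigma$ does not vanish at generic points.

Call $\eta\leftrightarrow\eta+\eta'$ a \emph{move} if $\eta'$ is one of these generators and Lemma \ref{lem:move} applies.
Any two points of $\Lambda$ are joined by moves that stay within a fixed distance of the segment between them.
To see this, cut the segment into short pieces, each inside one closed Weyl chamber, and replace each endpoint by a nearby lattice point of the same face.
Two nearby points of one monoid have a nearby common successor.

Let $B$ be an irreducible hypersurface and $S_B\subset\fa^*$ the span of its stabilizer in $\Lambda$.
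A move preserves $\ord_BI_\eta$ unless $B+\eta\subset\Sigma$, and such $\eta$ lie at bounded distance from $S_B$.
So there is a locally constant function $o_B$ on $\fa^*\setminus S_B$ with
\[
\ord_BI_\eta=o_B(\eta)\qquad\text{for $\eta$ far from $S_B$.}
\]
If no $\Lambda$-translate of $B$ lies in $\Sigma$, all these orders are zero and we set $o_B=0$ everywhere.
Otherwise $S_B$ contains no generic point.

\subsection{The product formula}
For $\mu\in\Lambda^+$ let $m\in\cD(V_\mu)$ and $m'\in\cD(V_\mu^*)$ be the multiplication operators, normalized by $[m',m]=1$.
Put $c_\mu=[m',m^\mu]$. This function is positive at $\kappa+\rho$ for almost all $\kappa$.
Let $f_\mu'\in V_{\mu^*}$ be the vector of weight $-\mu$ dual to $f_\mu$, so that $\av(f_\mu f_\mu')=1/\dim V_\mu$.
Put $d(\lambda)=\prod_\alpha\la\lambda+\rho_L,\alpha^\vee\ra$, where $\alpha$ runs over the roots of $U$.

\begin{lemma}\label{lem:c}
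\begin{enumerate}
\item $I_\mu=Rc_\mu$, and $c_{\mu+\mu'}$ is a constant multiple of $c_\mu\,c_{\mu'}(\cdot+\mu)$.
\item $c_\mu(\lambda)d(\lambda)=c_\mu(-\lambda-\mu)d(\lambda+\mu)$.
\item $c_\mu$ has degree zero, and its top degree part is $\eta\mapsto(f_\mu f_\mu')|_{X_\eta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $a\in\cD(V_\mu)$ write $a^\mu=m^\mu r$.
Then $a(f_\mu)f_\kappa=r(\kappa+\rho)f_{\kappa+\mu}$, so $r$ is a polynomial.
Apply this to $\mu^*$ and act by $w_0$: we get $a'^{\,-\mu}\in m'^{\,-\mu}R$ for $a'\in\cD(V_\mu^*)$.
Hence $I_\mu=Rc_\mu$.
The second claim follows as in Lemma \ref{lem:move}, since a product of multiplication operators is again one.

(2) Compare the trace of $m'^{\,-\mu}m^\mu$ on $V_\kappa$ with that of $m^\mu m'^{\,-\mu}$ on $V_{\kappa+\mu}$, and use \eqref{eq:flip} and Weyl's dimension formula.

(3) In \eqref{eq:component} for $m^\mu$, the numerators are $\ad\Omega-2(\lambda,\eta')-|\eta'|^2$.
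The operator $[m',(\ad\Omega)^km]\in Z$ has order at most $k$.
At a covector over $x$ with moment $\eta$, its symbol of degree $k$ is $\sum_i\bigl(P^i\cdot(2\eta)^kP_i\bigr)(x)$, where $(P_i)$ and $(P^i)$ are dual weight bases of $V_\mu$ and $V_{\mu^*}$.
Hence, for $x\in X_\eta$ and $\eta$ in general position,
\[
\lim_{s\to\infty}c_\mu(s\eta)=\sum_iP^i(x)\Bigl(\prod_{\eta'\neq\mu}\frac{\eta-(\eta,\eta')}{(\eta,\mu-\eta')}P_i\Bigr)(x).
\]
A weight vector vanishes on $X_\eta$ unless its weight lies in $\Lambda$.
So only the weight $\mu$ survives, and the limit is $f_\mu(x)f_\mu'(x)$.
It is nonzero by Lemma \ref{lem:fibre}.
\end{proof}

For primitive $\nu\in\Lambda^\vee$, let $m_\nu$ be the number of roots $\alpha$ of $U$ such that $\alpha^\vee|_\Lambda$ is proportional to $\nu$.
Let $d_\nu(x)$, with $x=\la\lambda,\nu\ra$, be the product of the corresponding factors of $d$.

\begin{theorem}\label{thm:product}
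There are monic rational functions $\varphi_\nu(x)$, indexed by the primitive $\nu\in\Lambda^\vee$ modulo $\pm W_X$, with the following properties.
\begin{enumerate}
\item For $\mu\in\Lambda^+$, the function $c_\mu$ is a positive multiple of $\displaystyle\prod_{\nu}\prod_{0\leq i<\la\mu,\nu\ra}\varphi_\nu(\la\lambda,\nu\ra+i)$.
\item If $B=\{\la\lambda,\nu\ra=s\}$ and $\la\eta,\nu\ra>0$, then $o_B(\eta)=\sum_{i\geq0}\ord_{s+i}\varphi_\nu$. For all other hypersurfaces $o_B=0$.
\item We have $\Theta=\Theta^+\sqcup-\Theta^+$, and $\varphi_\nu=x+(m_\nu+1)/2$ for $\nu\in\Theta$. If $\nu\in\Theta$ is a facet normal, then $(m_\nu+1)/2=\la\rho,\nu\ra$.
\item If $\nu$ is reflective, $\varphi_\nu$ has a simple pole at $0$, and its other zeros and poles are negative real numbers.
\item For all other $\nu$ we have $\varphi_\nu=1$ and $m_\nu=0$.
\end{enumerate}
\end{theorem}
By (5), no root of $U$ vanishes at a point of a chamber, so the parabolic subalgebra $\fq$ of the introduction is well defined.

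\begin{proof}
\emph{Step 1: linear factors.}
Let $\mu\in\Lambda^+$ be generic. Lemma \ref{lem:c} (1) gives
\begin{equation}\label{eq:telescope}
o_B(\mu)=\sum_{i\geq0}\ord_{B+i\mu}c_\mu .
\end{equation}
Suppose that $S_B$ has codimension at least two.
For every translate $B'$ of $B$, the function $o_{B'}$ is constant, and $\ord_{B'}c_\mu\geq0$ by Lemma \ref{lem:poles}.
For $B'=B-N\mu$ with $N$ large, \eqref{eq:symmetry} and \eqref{eq:telescope} give $o_{B'}(-\mu)=0$.
So $o_{B'}(\mu)=0$, every term of \eqref{eq:telescope} vanishes, and $o_B=0$.

The remaining $B$ are the hyperplanes $\la\lambda,\nu\ra=s$.
Write $o(\nu,s)$ for the value of $o_B$ on $\{\nu>0\}$.
By \eqref{eq:symmetry} it depends only on the $\pm W_X$-orbit of $\nu$, so we may assume that $\nu$ is positive somewhere on $C$.
If $N=\la\mu,\nu\ra>0$, then $\ord_Bc_\mu=o(\nu,s)-o(\nu,s+N)$.
The integers $N$ that occur have greatest common divisor one.
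Hence $\varphi_\nu=\prod_s(x-s)^{o(\nu,s)-o(\nu,s+1)}$ is a finite product, and it is $1$ for all but finitely many $\nu$.
This proves (2), and proves (1) up to a constant, first for generic $\mu$ and then for all $\mu$ by Lemma \ref{lem:c} (1).

Write $\varphi_\nu=P_\nu/D_\nu$.
Here $D_\nu=1$ if $\nu$ is not reflective, and $D_{\nu_\gamma}$ is $x$ or $x(x+\frac12)$ according as $k_\gamma$ is $1$ or $2$.
By Lemma \ref{lem:poles}, $\prod_{0\le i<N}P_\nu(x+i)$ is a polynomial.
So $\deg P_\nu\geq0$, with equality only if $P_\nu=1$.
If $\nu$ is a facet normal we can take $N=1$, and Lemma \ref{lem:poles} for $\eta=-\mu$ together with \eqref{eq:flip} shows that
\begin{equation}\label{eq:facet}
\text{$P_\nu$ is a polynomial vanishing at $-\la\rho,\nu\ra$.}
\end{equation}
Finally, Lemma \ref{lem:c} (2) gives
\begin{equation}\label{eq:fe}
\frac{d_\nu(x+1)}{d_\nu(x)}=\pm\frac{\varphi_\nu(x)}{\varphi_\nu(-x-1)}.
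\end{equation}

\emph{Step 2: counting degrees.}
Put $n(\nu)=\deg\varphi_\nu$.
By Lemma \ref{lem:c} (3), the function $\sum_\nu n(\nu)\max(\la\mu,\nu\ra,0)$ vanishes on $C$.
Since $n(-\nu)=n(\nu)$, each $\nu$ with $n(\nu)\neq0$ has constant sign on $C$.
In particular the constant in (1) is positive.
Let $\Xi$ be the set of those $\nu$ that are reflective or have $n(\nu)\ne0$, and call $\nu\in\Xi$ positive if it is nonnegative on $C$.
By \eqref{eq:facet}, $\Xi$ contains all facet normals.
We have $\sum_{\nu>0}n(\nu)\nu=0$.

Let $s=s_\gamma$ be a simple reflection, with $\nu_\gamma$ positive, and put $\Xi_s=\{\nu\in\Xi\mid\nu>0,\ s\nu<0\}$.
Applying $1-s$ to the last relation gives $\sum_{\nu\in\Xi_s}n(\nu)\nu=0$.
The only reflective element of $\Xi_s$ is $\nu_\gamma$, and it contributes $(\deg P_{\nu_\gamma})\nu_\gamma-\gamma^\vee$.
The other elements come in pairs $\{\nu,-s\nu\}$.
Each pair contributes $n(\nu)\la\gamma,\nu\ra\gamma^\vee$, a positive integral multiple of $\gamma^\vee$.
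So there are just two possibilities:
\begin{enumerate}
\item[(I)] $\Xi_s=\{\nu_\gamma\}$ and $\deg P_{\nu_\gamma}=k_\gamma$;
\item[(II)] $\Xi_s=\{\nu_\gamma,\nu,-s\nu\}$ with $n(\nu)=1$, $\nu-s\nu=\gamma^\vee$ and $P_{\nu_\gamma}=1$.
\end{enumerate}
As $\nu_\gamma$ is a nonnegative combination of facet normals, $\Xi_s$ contains a facet normal.
In case (I) it is $\nu_\gamma$.
In case (II) it is $\nu$ or $-s\nu$, because $\gamma^\vee$ is their sum.

The element $w_0$ reverses all signs.
So every non-reflective element of $\Xi$ is conjugate under $\pm W_X$ to an element of some $\Xi_s$, hence to a facet normal, and has $n=1$.
Thus these elements are exactly those of $\Theta$, and for them $\varphi_\nu=x+r$ by \eqref{eq:facet}.
Comparing the coefficients of $1/x$ in \eqref{eq:fe} gives $2r-1=m_\nu$.
If $\varphi_\nu=1$, it gives $m_\nu=0$.
This proves (3) and (5).

\emph{Step 3: the reflective factors.}
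Only case (I) remains. Put $\nu=\nu_\gamma$.
Let $L_\nu$ be the standard Levi subgroup centralizing the facet $C\cap\ker\nu$.
By (K1), $s_\gamma$ comes from the Weyl group of $L_\nu$.
So $m_\nu\geq1$ and $\gamma$ lies in the root lattice of $L_\nu$.
The $m_\nu$ roots of $L_\nu$ in $U$ satisfy $\alpha^\vee|_\Lambda=j_\alpha\nu$ with integers $j_\alpha\geq1$.
In particular $r=\la\rho,\nu\ra$ is positive.
If $k_\gamma=1$, then $\varphi_\nu=(x+r)/x$ and we are done.

Let $k_\gamma=2$. Then $P_\nu=(x+r)(x+r')$, and \eqref{eq:fe} reads
\[
\frac{d_\nu(x+1)}{d_\nu(x)}=\frac{(x+r)(x+r')(x+1)}{(x+1-r)(x+1-r')\,x}.
\]
Hence $r+r'=(m_\nu+1)/2$.
Suppose that $r'\leq0$, so that $r\geq1$.
Summing the orders of both sides over all real $x>-\frac12$ shows that $d_\nu$ has exactly one zero in $(-\frac12,\frac12]$, counted with multiplicity.
The zeros of $d_\nu$ are the numbers $-\la\rho_L,\alpha^\vee\ra/j_\alpha$.
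For a fixed value of $j_\alpha$, the integers $\la2\rho_L,\alpha^\vee\ra$ are the weights of a representation of the principal $\mathfrak{sl}_2$ of the dual group of $L$.
Each irreducible summand gives a zero in $(-\frac12,\frac12]$, and gives at least two if it is nontrivial and $j_\alpha\geq2$.
So there is only one summand altogether.

Now $\la\gamma,\nu\ra=1$, so $j_\alpha=\la\gamma,\alpha^\vee\ra$.
A nonzero dominant element of the root lattice of $L_\nu$ is not minuscule, so some $j_\alpha\geq2$.
The summand is therefore trivial and $m_\nu=1$.
Then $\alpha$ is simple and orthogonal to $\rho_L$, whence $r=1/j_\alpha<1$.
This contradiction shows that $r'>0$.
\end{proof}

\subsection{Translation of eigenspaces}
Since $R$ is factorial, the elements of shift $\eta$ in the free module $\cD(F_\eta)_R$ form a free module of rank one.
Let $e_\eta$ be a generator and put $p_\eta=[e_{-\eta},e_\eta]\in R$.
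For a $\cD$-module $\cM$, write $\cM_\lambda$ for the $\lambda$-eigenspace of $Z$.
An element of $\cD(F)_R$ acts on $\cM_\lambda$ by evaluating $R$ at $\lambda$.
In this way $e_\eta$ and $e_{-\eta}$ give $\fg$-homomorphisms
\[
E\colon\cM_\lambda\to F_\eta^*\otimes\cM_{\lambda+\eta},\qquad E'\colon F_\eta^*\otimes\cM_{\lambda+\eta}\to\cM_\lambda,\qquad E'E=p_\eta(\lambda).
\]

\begin{proposition}\label{prop:algebraic}
Let $\Gamma$ be a test cone for $\lambda\in\fa_\C^*$, and let $\eta\in\Lambda\cap\Gamma$ be sufficiently long.
Then $p_\eta(\lambda)\neq0$.
If $\lambda$ is real, $E$ is an isomorphism of $\cM_\lambda$ onto $\psi_\lambda^\eta(\cM_{\lambda+\eta})$.
\end{proposition}
\begin{proof}
For long $\eta\in\Gamma$, a neighbourhood of fixed width of the ray $\lambda+[1,\infty)\eta$ misses $\Sigma$.
Hence $\ord_BI_\eta=o_B(\eta)$ for every irreducible hypersurface $B$ through $\lambda$.
Let $B=\{\la\cdot,\nu\ra=s\}$ be such a hypersurface, with $\nu\in\cL$ and $\la\eta,\nu\ra>0$. Then $\re s\geq0$.
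So Theorem \ref{thm:product} shows that $\ord_BI_\eta=-1$ if $B$ is a mirror of $W_X$, and that $\ord_BI_\eta=0$ for every other $B$ through $\lambda$.

Choose $a,a'$ that attain this order, and write $a^\eta=e_\eta r$ and $a'^{\,-\eta}=e_{-\eta}r'$.
Then $[a',a^\eta]=r\,r'(\cdot+\eta)\,p_\eta$.
By Lemma \ref{lem:poles}, $r\Delta_\eta$ and $r'\Delta_{-\eta}$ are polynomials.
We have $\Delta_{-\eta}(\lambda+\eta)\neq0$, and the only factors of $\Delta_\eta$ that vanish at $\lambda$ are equations of mirrors, each occurring once.
Therefore $\ord_Bp_\eta\leq0$ for all $B$ through $\lambda$, that is, $p_\eta(\lambda)\neq0$.

Now let $\lambda$ be real.
On $F_\eta^*\otimes\cM_{\lambda'}$ consider
\[
\Pi=\prod_\beta\bigl(\Omega-|\lambda'+\beta+\rho_L|^2+|\rho+\rho_L|^2\bigr),
\]
where $\Omega$ acts diagonally and $\beta\neq-\eta$ runs over the $L$-dominant weights of $F_\eta^*$.
For $\cM=\C[X]$ and $\lambda'=\kappa+\rho$, the image of $\Pi$ lies in the unique copy of $V_{\kappa-\eta}$.
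This copy is the image of $E$ for almost all $\kappa$.
By Lemma \ref{lem:faithful}, the identity $EE'\Pi=p_\eta(\lambda'-\eta)\Pi$ holds for all $\cM$ and all $\lambda'$.
For $\lambda'=\lambda+\eta$, the operator $\Pi$ is invertible on $\psi^\eta_\lambda(\cM_{\lambda'})$ by \eqref{eq:fair}.
So this space is the image of $E$.
\end{proof}

\section{Square integrable eigenfunctions}\label{sec:5}

\subsection{Decay at infinity and the proof of Theorem \ref{thm:translation}}
We use the following form of Hardy's inequality on $L^2((0,1),dt/t)$.
If $s\in\R$ is not the real part of a root of the polynomial $P$, then $P(t\partial_t)$ has a bounded right inverse on $t^sL^2$.
Its kernel is spanned by functions $t^c\log^jt$ with $P(c)=0$.

\begin{proposition}\label{prop:decay}
Let $\lambda\in\fa_\C^*$, $a\geq0$ and $e\in\cD(F)_R$.
Assume that for every boundary valuation $v$, every $w\in W_X$ and every $\eta$ with $e^\eta\neq0$,
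\[
\re\la w\lambda,v\ra>0\ \Longrightarrow\ \re\la w(\lambda+\eta),v\ra>-a .
\]
Then $e$ maps $F\otimes\cE_\lambda$ into $\bt^{-a}H^\infty$.
\end{proposition}
\begin{proof}
We work in a chart as in Section \ref{sec:boundary}, on a box where $0<t_i<1$.
After multiplying functions by $\prod t_i^{\la\rho,v_i\ra}$, the measure is equivalent to $\prod(dt_i/t_i)\,dy$, and $\vartheta_i=t_i\partial_{t_i}$.
Fix $f\in\cE_\lambda$ and a vector of $F$, and write $e$ also for the resulting element of $\cD\otimes_ZR$.

\emph{Step 1: an identity of operators.}
Fix one variable $t=t_i$.
Let $R_\lambda$ be the local ring of $R$ at $\lambda$, which is flat over $Z$, and put $\cN^k=\cV^k\otimes_ZR_\lambda$.
By Lemma \ref{lem:indicial}, $\cN^k/\cN^{k+1}$ is torsion free over $R_\lambda$ and is killed by $\prod_w(\vartheta-k-l_w)$.
Let $W^+=\{w\mid\re l_w(\lambda)>0\}$.
The factors with $w\in W^+$ are comaximal with the others.
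So $\cN^k/\cN^{k+1}$ is the direct sum of a plus part, killed by the former, and a minus part, killed by the latter.

Call an element of $\bigcup_k\cN^k$ \emph{negative} if it is sent into $\cN^1$ by a product of factors $\vartheta-l_w-j$ with $w\notin W^+$ and $j\in\Z$.
For $w\notin W^+$ and $w'\in W^+$, the function $l_w-l_{w'}$ is not constant.
By torsion freeness, the class of a negative element of $\cN^k$, $k\leq0$, therefore lies in the minus part.

Let $M$ be large. Write
\[
\prod_{w}\prod_{j=0}^M(\vartheta-l_w-j)=q^-(\vartheta)\,q(\vartheta),
\]
where $q$ collects the factors with $\re l_w(\lambda)+j>0$.
This product lies in $\cN^{M+1}$, and $q^-$ involves only $w\notin W^+$.
Since $q$ is comaximal with the factors $\vartheta-l_w$, $w\notin W^+$, the elements $Dq(\vartheta)$ with $D\in\cV^k$ span the minus part of $\cN^k/\cN^{k+1}$ over $R_\lambda$.
For $k\geq-M$ these elements are negative.
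Indeed, modulo $\cV^1$ the operator $D$ is a sum of eigenvectors $D_j$ of $\ad\vartheta$ with integral eigenvalues $j$, and $q^-(\vartheta-j)D_jq(\vartheta)\equiv D_jq^-(\vartheta)q(\vartheta)\equiv0$ modulo $\cN^1$.
By successive approximation, every negative element of $\cN^{-M}$ lies in $\cV^{-M}q(\vartheta)R_\lambda+\cN^1$.

A nonzero $R$-multiple of $e$ is a sum of elements $e'$ with $ze'=e'z(\cdot+\eta)$, one for each $\eta$ with $e^\eta\ne0$.
We may assume that they and $e$ lie in $\cN^{-M}$.
By Lemma \ref{lem:indicial} and torsion freeness, the product
\[
\prod_\eta\prod_w\prod_{j=0}^M\bigl(\vartheta-l_w-\la w\eta,v\ra-j\bigr)
\]
sends $e$ into $\cN^1$.
Let $p(\vartheta)$ be the part of this product with $w\in W^+$.
Then $p(\vartheta)e$ is negative, so
\begin{equation}\label{eq:identity}
p(\vartheta)e\in\cV^{-M}q(\vartheta)R_\lambda+\cN^1 .
\end{equation}

\emph{Step 2: almost every line.}
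Evaluate at $\lambda$.
On almost every line parallel to the $t$-axis, all functions in $\cV^0f$ are in $L^2$.
On such a line $q(\vartheta)f\in L^2$ and $q^-(\vartheta)q(\vartheta)f\in t^{M+1}L^2$.
The roots of $q^-$ have real part at most zero, so $q^-(\vartheta)$ is injective on $L^2$.
Hence $q(\vartheta)f\in t^{M+1}L^2$.
The same holds for its derivatives by $\vartheta$ and by the other variables.
Now \eqref{eq:identity} gives $p(\vartheta)ef\in tL^2$.
By hypothesis the roots of $p$ have real part greater than $-a$.
So $ef\in t^{-a}L^2$ on almost every line.

\emph{Step 3: uniformity.}
Let $\cG$ be the $Z$-module generated by $e(F\otimes\cE_\lambda)$.
It is $\fg$-stable, it lies in $\bt^{-A}H^\infty$ for some integer $A\geq a$, and it is killed by an ideal of finite codimension in $Z$.
Step 2 applies to all its elements, since $ze$ satisfies the same hypothesis as $e$.
By Lemma \ref{lem:indicial} there is a nonzero polynomial $P$ such that $P(\vartheta_1)\cG$ lies in $t_1^{A+1}$ times the span of $\cG$ over the smooth functions on the closed box.
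If a function $g$ of $t_1$ belongs to $t_1^{-a}L^2$, then Hardy's inequality and the finite dimension of $\ker P(\vartheta_1)$ give
\[
\|t_1^ag\|\leq c\bigl(\|t_1^{-1}P(\vartheta_1)g\|+\|g\|_{L^2(1/2,1)}\bigr)
\]
with $c$ independent of $g$.
Integrate the square of this estimate over the other variables.
This improves the weight of $\cG$ in $t_1$ from $t_1^{-A}$ to $t_1^{-a}$ and keeps the weights in the other variables.
Repeating the argument for $t_2,\dots,t_r$ gives $\cG\subset\bt^{-a}L^2$.
As $\cG$ is $\fg$-stable, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:translation}]
Let $0\neq f\in\cE_\lambda$, let $\Gamma$ be a test cone for $\lambda$, and let $\eta\in\Lambda\cap\Gamma$ be long.
By Proposition \ref{prop:algebraic} we have $Ef\neq0$.
Proposition \ref{prop:decay} with $a=0$ gives $Ef\in F_\eta^*\otimes\cE_{\lambda+\eta}$.
So \eqref{eq:hermitian} holds for all these $\lambda+\eta$, and a single element of $W_X$ serves for a Zariski dense set of $\eta$.
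It follows that $\sigma=-w_0$ and $\bar\lambda=\lambda$.

Suppose that a reflection $s_\gamma$ fixes $\lambda$.
The divided difference $\tilde e=(e_\eta-s_\gamma e_\eta)/\gamma^\vee$ lies in $\cD(F_\eta)_R$ and has the shifts $\eta$ and $s_\gamma\eta$.
Proposition \ref{prop:decay} applies to it with $a=0$, so $\tilde ef$ has values in $H^\infty$.
At $\lambda$ we have
\[
(\Omega-\Omega(\lambda+\eta))\,\tilde ef=2(\eta,\gamma)\,e_\eta f,\qquad(\Omega-\Omega(\lambda+\eta))\,e_\eta f=0.
\]
Since $\Omega$ is symmetric on $H^\infty$ and $(\eta,\gamma)\neq0$, this forces $e_\eta f=0$, a contradiction.
So $\lambda$ is $W_X$-regular.

Now let $\lambda$ be real and $W_X$-regular.
If $\sigma\neq-w_0$, all eigenspaces vanish by the above.
Otherwise, by Proposition \ref{prop:algebraic} it remains to see that $E'$ maps $F_\eta^*\otimes\cE_{\lambda+\eta}$ into $\cE_\lambda$.
If $\la w(\lambda+\eta),v\ra>0$, then $\la w\lambda,v\ra\geq0$ because $\Gamma$ is a test cone.
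So Proposition \ref{prop:decay} applies to $e_{-\eta}$ for every $a>0$, and Lemma \ref{lem:isolated} (2) completes the proof.
\end{proof}

\subsection{Real points and the proof of Theorem \ref{thm:large}}
Let $\eta\in\Lambda\cap\cC$ be generic.
For a frame $\iota=\Ad^*(g)|_{\fa^*}$ put $\xi=\iota\eta$ and $X_\xi=gX_\eta$.

\begin{lemma}\label{lem:real}
The function $\omega_\iota$ is multiplicative.
The variety $X_\xi$ is defined over $\R$, and it has a real point if and only if $\omega_\iota=\varepsilon_\cC$.
In that case $X_\xi(\R)$ is a single orbit $T/S$, and the characters of $T$ that are trivial on $S$ are the elements of $\iota\Lambda$.
\end{lemma}
\begin{proof}
Since $\xi$ is imaginary and $-\sigma\in W_X$, the map $\zeta\mapsto-\bar\zeta$ of $T^*X$ preserves $\Phi^{-1}(\xi)\cap\Psi^{-1}(\eta)$.
So $X_\xi$ is defined over $\R$.
It is a torsor under a torus, with monomial coordinates $f_\mu^\iota$.
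On it the function $f^\iota_\mu\overline{f^\iota_\mu}$ is a nonzero real constant $h(\mu)$, and $h$ is multiplicative.
The real points are given by the equations $|f^\iota_\mu|^2=h(\mu)$.
They exist exactly when $h$ is positive, and then $T$ acts transitively on them through the characters $\iota\mu$.

The vector $\overline{f^\iota_\mu}$ is a multiple of $gf_\mu'$, and the factor has the sign $\omega_\iota(\mu)$.
By Lemma \ref{lem:c} (3) and Theorem \ref{thm:product}, the sign of $f_\mu f_\mu'$ on $X_\eta$ is $\varepsilon_\cC(\mu)$, because the reflective factors are positive at infinity in $\cC$.
Hence $\sgn h(\mu)=\omega_\iota(\mu)\varepsilon_\cC(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large} (2)]
By Lemma \ref{lem:real} there is a covector $\zeta$ at a real point with $\Phi(\zeta)=\xi$ and $\Psi(\zeta)=\eta$. It is purely imaginary.
In coordinates $y$ centred at that point, let $u_N$ be the unit vector proportional to $\chi(\sqrt Ny)e^{N\zeta(y)}$, where $\chi$ is a bump function.
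For a differential operator $D$ of order $k$ with symbol $D_k$ we have $\|N^{-k}Du_N-D_k(\zeta)u_N\|\to0$.
Apply this to generators of $Z$ and of the centre of $U(\fk_\C)$.
We find a $K$-type with an extremal weight $N\xi+o(N)$ on which the spectrum of $Z$ contains a point $N\eta+o(N)$.
This point is a real eigenvalue by Lemma \ref{lem:isolated} (1).
\end{proof}

For the other part we use \cite[Theorem 1.5]{HO24}.
It provides a constant with the following property.
Let $\pi$ be in the support of $L^2(X(\R))$, and suppose that each representative in $\fa_\C^*+\rho_L$ of its infinitesimal character pairs with every coroot outside $L$ to at least this constant in absolute value.
Then $\pi$ is the quantization of a semisimple coadjoint orbit $G\cdot\xi'$ in the good range, whose complexified stabilizer is conjugate to $L$.
When the infinitesimal character is real, $\xi'$ is elliptic and this means that $\pi=A_\fq(\xi'-\rho(\fu))$, with $\fq$ defined by $\xi'$.

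\begin{proof}[Proof of Theorem \ref{thm:large} (1)]
Put $\lambda_N=\lambda+N\eta$.
The coroots whose pairing with $\lambda_N+\rho_L$ stays bounded are those of $L$.
So for large $N$ the quoted theorem applies to each irreducible summand of $\cE_{\lambda_N}$, and $\xi'=\Ad^*(g)\lambda_N\in\sqrt{-1}\ft^*$ with $g$ in a fixed finite set.
As $\eta$ is generic, this forces $\Ad^*(g)\fa^*\subset\sqrt{-1}\ft^*$ for large $N$.
Thus each summand has the form $\pi(\iota,\lambda_N)$.

Fix $\iota$ and suppose that $\pi(\iota,\lambda_N)$ occurs for infinitely many $N$.
We prove (a) and (b), and that it cannot occur twice for infinitely many $N$.
Let $f_N$ be a unit vector of weight $\tau_N=\iota\lambda_N+\delta_\iota$ in the lowest $K$-type of one copy.
We pass to subsequences freely.

\emph{Step 1: approximate equations.}
Put $\fn=(\fu\cap\fk_\C)\oplus(\bar\fu\cap\fs_\C)$.
The vector $f_N$ is killed by $\fu\cap\fk_\C$ and is an eigenvector of $\fl_\iota\cap\fk_\C$.
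Take orthonormal bases $(Y_a)$ of $\fu\cap\fs_\C$ and $(Y'_b)$ of $\fl_\iota\cap\fs$.
The eigenvalues of $\Omega_K-\Omega$ and of $\sum[Y_a,\bar Y_a]$ on $f_N$ give
\begin{align*}
\sum\|Y_af_N\|^2+\sum\|\bar Y_af_N\|^2+\sum\|Y_b'f_N\|^2&=2(\iota\lambda_N,\rho(\fu\cap\fs_\C))+O(1),\\
\sum\|Y_af_N\|^2-\sum\|\bar Y_af_N\|^2&=2(\iota\lambda_N,\rho(\fu\cap\fs_\C))+O(1).
\end{align*}
Consequently
\begin{equation}\label{eq:approx}
\|(Y-N\xi(Y))f_N\|=\begin{cases}O(1)&\text{for $Y\in\fn\oplus\fl_\iota$,}\\O(\sqrt N)&\text{for $Y\in\fg_\C$.}\end{cases}
\end{equation}
By ellipticity, the Sobolev norm of order $k$ of $f_N$ is $O(N^k)$.

\emph{Step 2: concentration.}
Let $\varpi$ be a weak limit of the probability measures $|f_N|^2dx$ on the compact space $\overline X(\R)$.
Consider an operator $D=\sum_{|I|\leq k}a_IY^I$ with monomials $Y^I$ in $\fg$ and coefficients that are smooth on $\overline X(\R)$.
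By Step 1,
\[
N^{-k}(Df_N,f_N)\longrightarrow\int\sum_{|I|=k}a_I\xi^I\,d\varpi .
\]
Let $x$ be in the support of $\varpi$.
Taking for $D$ a section of the bundle $\fh_x$, which acts by zero, we see that $\xi|_{\fh_x}=0$.
So $\xi$ defines a purely imaginary logarithmic covector at $x$.
Taking for $D$ a function times an element of $Z$, we see that the symbols of $Z$ have at this covector the same values as at $\eta$.
If $x$ were on the boundary, Lemma \ref{lem:indicial} would show that the symbol of $\vartheta$ equals some $\la w\eta,v\ra$.
But that symbol is purely imaginary, while these numbers are real and nonzero.
Hence $x\in X_\xi(\R)$, and (b) follows from Lemma \ref{lem:real}.

For $Y\in\fh_x$ we have $(Yf_N)(x)=0$.
So \eqref{eq:approx} also gives $\int\|\xi|_{\fh_x}\|^2|f_N|^2dx=O(1/N)$.
By Lemma \ref{lem:fibre} (1), over a small neighbourhood of $X_\xi(\R)$ we get
\begin{equation}\label{eq:moment}
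\int\operatorname{dist}(x,X_\xi(\R))^2\,|f_N(x)|^2\,dx=O(1/N).
\end{equation}

\emph{Step 3: the Gaussian limit.}
Fix $x\in X_\xi(\R)$. Its stabilizer in $T$ is $S$.
Choose a slice to the $T$-orbit at $x$, with coordinates $y\in\R^n$ in which $S$ acts linearly.
Let $\zeta(y)$ be the restriction to the slice of the covector at $x$ defined by $\xi$. It is $S$-invariant. Put
\[
g_N(y)=N^{-n/4}e^{-\sqrt N\zeta(y)}f_N(y/\sqrt N).
\]
Let $Y\in\fg_\C$ be a weight vector for $T$.
Along the slice, write its vector field as $\sum b_i(y)\partial_i+Y'(y)$ with $Y'(y)\in\ft_\C$.
The function $h_Y=\sum b_i\partial_i\zeta+\xi(Y')-\xi(Y)$ vanishes at $0$.
As $f_N$ has weight $N\xi+O(1)$, the rescaling takes $N^{-1/2}(Y-N\xi(Y))f_N$ to
\[
\Bigl(\sum b_i(y/\sqrt N)\,\partial_i+\sqrt N\,h_Y(y/\sqrt N)+O(N^{-1/2})\Bigr)g_N .
\]
The absolute values of all functions involved are $T$-invariant, so their norms near the orbit can be computed on the slice.
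By \eqref{eq:approx}, the $g_N$ are bounded in $H^1_{\mathrm{loc}}$.
By Step 2 and \eqref{eq:moment}, no mass escapes.
So a subsequence converges to a nonzero $g_\infty\in L^2(\R^n)$, and inner products pass to the limit up to a fixed positive constant.
Again by \eqref{eq:approx},
\begin{equation}\label{eq:gauss}
\Bigl(\sum b_i(0)\,\partial_i+dh_Y(0)(y)\Bigr)g_\infty=0\qquad(Y\in\fn\oplus\fl_\iota).
\end{equation}

The image of $\fh_x$ in $\fg_\C/\fl_\iota$ is a Lagrangian subspace by Lemma \ref{lem:fibre} (2), and it is stable under conjugation.
The Hermitian form $\xi([Y,\bar Y])$ is definite on $\fn$.
So these two subspaces of half dimension are transverse, and $\fn\oplus\fl_\iota$ maps onto the tangent space at $x$.
Therefore \eqref{eq:gauss} expresses each $\partial_ig_\infty$ as a linear function times $g_\infty$.
Its solutions form a space of dimension one, and $g_\infty(0)\neq0$.

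Two orthogonal copies of $\pi(\iota,\lambda_N)$ would give two orthogonal nonzero solutions.
So the multiplicity is one for large $N$.
Finally, $S$ acts on $g_N$ by the character $\tau_N|_S$.
This character does not depend on $N$, because $\xi\in\iota\Lambda$.
It is trivial since $g_\infty(0)\neq0$.
By Lemma \ref{lem:real}, this is condition (a).
\end{proof}

\begin{remark}
Differential operators preserve supports.
So Step 2 shows that the summand $\pi(\iota,\lambda)$ of Theorem \ref{thm:main} is carried by the $G$-orbit in $X(\R)$ that contains $X_{\iota\eta}(\R)$, for $\eta$ as in the proof of that theorem.
This determines the discrete series of each orbit separately.
\end{remark}

\subsection{Proof of Corollary \ref{cor:linear}}
Let $G'$ be $\SL_{2n}(\R)$ or $\SL_n(\HH)$.
Take $G=G'\times\mathrm U(1)$ and $H=\{(h,\det h)\mid h\in\GL_n(\C),\ |\det h|=1\}$.
Then $X=\SL_{2n}/(\SL_n\times\SL_n)$ and $X(\R)=G'/\SL_n(\C)$.
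Write $(k_1,\dots,k_n;l)$ for the weight $\frac12(k_1,\dots,k_n,-k_n,\dots,-k_1)$ of $\SL_{2n}$ together with the weight $l$ of $\mathrm U(1)$.
By \cite{Kra79},
\[
\Lambda=\{k_1\equiv\dots\equiv k_n\equiv l\bmod2\},\qquad C=\{k_1\geq\dots\geq k_n\geq|l|\}.
\]
The group $W_X$ is that of the symmetric quotient of $X$, and consists of the signed permutations of the $k_i$.
Hence $\Theta^+=\{(k_i\pm l)/2\}$.
Let $\mu_i\in\Lambda$ have $k_i=2$ and all other coordinates zero.
Then $\varepsilon_\cC(\mu_i)=\sgn(k_i^2-l^2)$ on $\cC$.

There is one frame for $\SL_n(\HH)$.
There are two for $\SL_{2n}(\R)$, exchanged by a matrix of determinant $-1$.
Such a matrix multiplies the invariant Hermitian form of $V_{(k;l)}$ by $(-1)^l$, so the two characters $\omega_\iota$ are distinct and agree on the $\mu_i$.
In both cases $\delta_\iota=\pm\iota(1,\dots,1;0)$, so (a) says that the $k_i$ and $l$ are integers with every $k_i-l$ odd.

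Consider block diagonal elements of $\mathfrak{su}(2)^n$ or $\mathfrak{sl}_2(\R)^n$ whose blocks all have $\mathfrak u(1)$-component $-l$.
They give real points of $X_\xi$ when all $k_i>|l|$ in the first case, and when all $k_i<|l|$ in the second.
By Lemma \ref{lem:real}, $\omega_\iota(\mu_i)=\epsilon$ for every frame.
Moreover (b) holds for exactly one frame if $\sgn(k_i^2-l^2)=\epsilon$ for all $i$, and for no frame otherwise.
By \eqref{eq:root},
\[
\sgn(k_i^2-l^2)=\varepsilon(\phi_{k_i}\otimes\phi_{-l})\,\chi_l(-1).
\]
Here $\fq$ is a Borel subalgebra, so $\pi(\iota,\lambda)$ is a fundamental series representation.
Extend it trivially to the positive scalars, and induce to $\GL_{2n}(\R)$ in the split case.
The result is the irreducible representation with $L$-parameter $\bigoplus_i\phi_{k_i}$, which proves the corollary.
\qed

\begin{thebibliography}{DKKS21}
\bibitem[BZSV24]{BZSV24} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
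\bibitem[BB96]{BB96} F. Bien and M. Brion, \emph{Automorphisms and local rigidity of regular varieties}, Compositio Math. 104 (1996).
\bibitem[DKKS21]{DKKS21} P. Delorme, F. Knop, B. Kr\"otz and H. Schlichtkrull, \emph{Plancherel theory for real spherical spaces: construction of the Bernstein morphisms}, J. Amer. Math. Soc. 34 (2021).
\bibitem[FJ80]{FJ80} M. Flensted-Jensen, \emph{Discrete series for semisimple symmetric spaces}, Ann. of Math. 111 (1980).
\bibitem[GGP12]{GGP12} W. T. Gan, B. H. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[HO24]{HO24} B. Harris and Y. Oshima, \emph{On the asymptotic support of Plancherel measures for homogeneous spaces}, Duke Math. J. 173 (2024); numbering as in arXiv:2201.11293.
\bibitem[He17]{He17} H. He, \emph{On the Gan--Gross--Prasad conjecture for $U(p,q)$}, Invent. Math. 209 (2017).
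\bibitem[KO77]{KO77} M. Kashiwara and T. Oshima, \emph{Systems of differential equations with regular singularities and their boundary value problems}, Ann. of Math. 106 (1977).
\bibitem[KV95]{KV95} A. W. Knapp and D. A. Vogan, \emph{Cohomological induction and unitary representations}, Princeton University Press, 1995.
\bibitem[Kno90]{Kno90} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. 99 (1990).
\bibitem[Kno94a]{Kno94a} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994).
\bibitem[Kno94b]{Kno94b} F. Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. 140 (1994).
\bibitem[Kno00]{Kno00} F. Knop, \emph{Construction of commuting difference operators for multiplicity free spaces}, Selecta Math. 6 (2000).
\bibitem[Kob94]{Kob94} T. Kobayashi, \emph{Discrete decomposability of the restriction of $A_\fq(\lambda)$ with respect to reductive subgroups and its applications}, Invent. Math. 117 (1994).
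\bibitem[KO13]{KO13} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).
\bibitem[Kr\"a79]{Kra79} M. Kr\"amer, \emph{Sph\"arische Untergruppen in kompakten zusammenh\"angenden Liegruppen}, Compositio Math. 38 (1979).
\bibitem[KKOS20]{KKOS20} B. Kr\"otz, J. J. Kuit, E. M. Opdam and H. Schlichtkrull, \emph{The infinitesimal characters of discrete series for real spherical spaces}, Geom. Funct. Anal. 30 (2020).
\bibitem[Lun72]{Lun72} D. Luna, \emph{Sur les orbites ferm\'ees des groupes alg\'ebriques r\'eductifs}, Invent. Math. 16 (1972).
\bibitem[MR19]{MR19} C. M\oe glin and D. Renard, \emph{S\'eries discr\`etes des espaces sym\'etriques et paquets d'Arthur}, arXiv:1906.00725.
\bibitem[NV21]{NV21} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[OM84]{OM84} T. Oshima and T. Matsuki, \emph{A description of discrete series for semisimple symmetric spaces}, Adv. Stud. Pure Math. 4 (1984).
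\bibitem[Sak13]{Sak13} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. 135 (2013).
\bibitem[SV17]{SV17} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[ST23]{ST23} M. Suzuki and H. Tamori, \emph{Epsilon dichotomy for linear models: the Archimedean case}, Int. Math. Res. Not. (2023).
\bibitem[Vog88]{Vog88} D. A. Vogan, \emph{Irreducibility of discrete series representations for semisimple symmetric spaces}, Adv. Stud. Pure Math. 14 (1988).
\bibitem[WZ22]{WZ22} C. Wan and L. Zhang, \emph{Multiplicities for strongly tempered spherical varieties}, arXiv:2204.07977.
\end{thebibliography}

\end{document}
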